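# The inverse resonance problem for the Schrödinger operator in even dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let
$$H_V=-\Delta+V\quad\text{in }L_2(\mathbb R^d),$$
where $d$ is even and $V$ is real, bounded and compactly supported. The resolvent of $H_V$ continues meromorphically to the Riemann surface of the logarithm, and its poles are the resonances. They are known to control the determinant of the scattering matrix. Our main result is that they determine all its eigenvalues at every energy. Consequently they determine a radial potential. Moreover, smooth potentials with given resonances and support in a fixed ball form a compact set in $C^\infty$, with no a priori bound. The main result also holds for plane obstacles. There the resonances determine the interior Dirichlet spectrum, and every ellipse is determined by its resonances.

**1. Introduction.**

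A resonance describes a state that oscillates at a definite frequency and leaks to infinity at a definite rate. For open systems resonances play the part of eigenvalues; see the survey [1] and the monograph [2].

On the half-line, the eigenvalues and resonances determine a compactly supported potential [3], and those in a large disk determine it approximately. The first such estimate is due to Marletta, Shterenberg and Weikard [4]. It was sharpened by Geynts and Shkalikov [5], whose paper is our starting point, and extended to Robin conditions in [6]. These results rest on the fact that one scalar function, the Jost function, is recovered from its zeros and carries all the scattering data.

The half-line problem describes one partial wave of a radial potential. In $\mathbb R^d$ the resonances of all partial waves are mixed, the scattering matrix $S(\lambda)$ is an operator, and factorization theorems reach only its determinant. Accordingly, the known results concern quantities read off from $\det S$ or from trace formulas. They include heat invariants and regularity [7, 8], the rigidity of the ball [9], and the recovery of certain symmetric analytic obstacles [10]. Compactness of isoresonant sets is known for $d\le3$ [8, 11]; in higher dimensions it has required additional a priori assumptions, as on closed manifolds [12]. Monotone radial potentials were recovered in [13] from the resonances for a sequence of values of Planck's constant.

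We show that in even dimensions the resonances contain much more.

- They determine every eigenvalue of $S(\lambda)$ for every $\lambda>0$ (Theorem 1).
- They determine a bounded radial potential among radial potentials, without angular momentum labels (Theorem 2).
- They bound all Sobolev norms of a smooth potential, which gives compactness in every even dimension (Theorem 3).
- For a plane obstacle they determine the interior spectrum. They determine every ellipse, and families of obstacles with arbitrarily many parameters, among all obstacles. Axially symmetric obstacles admit no nontrivial symmetric isoresonant deformation (Theorem 4).

The formula for passing between sheets (Lemma 2) is known. It was used to count resonances in [14, 15], in [15] together with the duality theorem of Eckmann and Pillet [16]. The control of $\det S$ by the resonances of a potential is the main tool of Christiansen [8]. We prove it by a different argument, which covers obstacles and assumes nothing at zero energy. To our knowledge, the passage from the determinant to the individual eigenvalues and the consequences listed above are new. The method gives nothing in odd dimensions, and it does not decide whether an arbitrary potential is determined up to a rigid motion.

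A *potential* is a real bounded compactly supported function on $\mathbb R^d$, $d$ even. An *obstacle* is a bounded domain $\mathcal O\subset\mathbb R^2$ whose boundary $\Gamma$ is a $C^\infty$ Jordan curve; its operator is the exterior Dirichlet Laplacian. A *scatterer* is either of these. We write $s_j$ for singular values, $\mathfrak S_p$ for the Schatten classes and $\det_p$ for regularized determinants.

**2. Preliminary estimates.**

We use $w=\log\lambda$ as a global coordinate on the Riemann surface and put $\mu=\lambda^2=e^{2w}$. The physical sheet is $0<\operatorname{Im}w<\pi$. The free resolvent $R_0(\lambda)$ has kernel $\frac i4\big(\frac{\lambda}{2\pi r}\big)^{d/2-1}H^{(1)}_{d/2-1}(\lambda r)$, where $r=|x-y|$. The order of the Hankel function is an integer, so its series gives
$$R_0(\lambda)=A(\mu)+wB(\mu),\qquad B(\mu;x,y)=-\frac{\mu^{d/2-1}}{(2\pi)^d}\int_{S^{d-1}}e^{i\lambda\omega\cdot(x-y)}\,d\omega,$$
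with kernels $A$ and $B$ entire in $\mu$. From now on $\mu$ and $w$ are independent variables, unless we restrict to *the curve* $\mu=e^{2w}$.

For a potential supported in $\{|x|\le a\}$, put
$$M(\mu,w)=I+V\big(A(\mu)+wB(\mu)\big)\quad\text{on }L_2(|x|<a),\qquad p=d.$$

For an obstacle, regard $A$ and $B$ as integral operators on $\Gamma$. Fix $L>\operatorname{diam}\Gamma$, and let $G$ have kernel $\frac1{2\pi}\log(L/|x-y|)$. This operator is positive and maps $H^s(\Gamma)$ isomorphically onto $H^{s+1}(\Gamma)$. Moreover, $G=A(0)+w_*B(0)$ for a number $w_*$ depending only on $L$. Put
$$M(\mu,w)=G^{-1}\big(A(\mu)+wB(\mu)\big)\quad\text{on }L_2(\Gamma),\qquad p=1.$$

In both cases we write $M=I+K(\mu)+wT(\mu)$.

**Lemma 1.** *The functions $K$ and $T$ are entire with values in $\mathfrak S_p$ and $\mathfrak S_1$, and the Taylor coefficients of $T$ have finite rank. If $|\mu|\ge1$ and $\mu=e^{2w_0}$ with $0\le\operatorname{Im}w_0<\pi$, then*
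$$\|K(\mu)+w_0T(\mu)\|_{\mathfrak S_p}\le C|\mu|,\qquad s_j(T(\mu))\le\exp\big(C|\mu|^{1/2}-cj^{1/d}\big).$$

**Proof.** The kernel $B$ equals $\sum_k\beta_k\mu^{k+d/2-1}|x-y|^{2k}$ with $|\beta_k|\le C/k!^2$. The terms with $k<n$ give an operator of rank at most $(2n)^d$. The remainder and its first derivatives are bounded by $\exp(C|\mu|^{1/2}-n)$. This proves the assertions about $T$.

For a potential, $K+w_0T=VR_0(\lambda)$ with $\lambda=e^{w_0}$ in the closed physical sheet. There the cut-off free resolvent has norm $O(|\lambda|)$ from $L_2$ to $H^2$. Hence $s_j(K+w_0T)\le C|\lambda|j^{-2/d}$.

For an obstacle, $K+w_0T=G^{-1}(R_0(\lambda)-G)$. The expansions of $H_0^{(1)}$ for $|\lambda r|\le1$ and $|\lambda r|\ge1$ bound the kernel of $R_0(\lambda)-G$, and its derivatives of order at most two, by $C|\mu|(1+|\log r|)$. So this operator has Hilbert–Schmidt norm $O(|\mu|)$ from $L_2$ to $H^2$. The map $G^{-1}:H^2\to L_2$ is also Hilbert–Schmidt.

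Analyticity in the Schatten norms follows from these bounds and Cauchy's formula. ∎

For $\lambda>0$ the operator $S(\lambda)$ is unitary on $L_2(S^{d-1})$, and $S(\lambda)-I$ is trace class and continuous in $\lambda$. If $z_n$ are the eigenvalues of $S(\lambda)$ other than $1$, put
$$F_\lambda(m)=\det\big(I+m(S(\lambda)-I)\big)=\prod_n\big(1+m(z_n-1)\big),\qquad m\in\mathbb C.$$

**Lemma 2.** *Let $\lambda>0$, $\mu=\lambda^2$ and $w=\log\lambda$. For an obstacle assume that $\mu$ is not an interior Dirichlet eigenvalue. Then*
$$F_\lambda(m)=\det\big(M(\mu,w)^{-1}M(\mu,w+i\pi m)\big),\qquad m\in\mathbb C.\tag{1}$$

**Proof.** Let $Eu(\omega)=\int e^{-i\lambda\omega\cdot x}u$, the integral being over the ball or over $\Gamma$. Let $\kappa=(2\pi)^{-d}\lambda^{d-2}$, and let $W=V$ or $W=G^{-1}$. Then $T=-\kappa WE^*E$. The operator $M(\mu,w)$ is invertible, and the stationary representation of the scattering matrix [16, 17] is
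$$S(\lambda)=I-i\pi\kappa\,EM(\mu,w)^{-1}WE^*.$$
The right side of (1) equals $\det(I-i\pi m\kappa M^{-1}WE^*E)$. A cyclic permutation of the factors gives $F_\lambda(m)$. ∎

**3. Statement of the problem.**

The resonances are the poles of the continued cut-off resolvent. Let $\mathfrak m(w)$ be the multiplicity at $w$. The poles on the physical sheet, which correspond to negative eigenvalues, are included. For a potential the resonances are the zeros of $\det_dM(e^{2w},w)$, with the same multiplicities.

Two scatterers are *isoresonant* if they have the same function $\mathfrak m$. Nothing is assumed at $\lambda=0$. We ask what such scatterers have in common.

By Lemma 2, $D(w)=\det S(e^w)$ continues meromorphically as
$$D(w)=\det\big(M(e^{2w},w)^{-1}M(e^{2w},w+i\pi)\big).\tag{2}$$
Its order at $w$ is $\mathfrak m(w+i\pi)-\mathfrak m(w)$; see [14]. Hence isoresonant scatterers satisfy
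$$D_1=e^{g}D_2\quad\text{with an entire function }g.\tag{3}$$

For finite data we use the following notion. The resonances of two potentials are *$(R,\varepsilon)$-close* if there is a bijection between parts of the two resonance multisets that moves each point of the $w$-plane by at most $\varepsilon$, and these parts contain all resonances with $|w|<R$.

**4. Method of the proof.**

The function (2) is the restriction to the curve of a function of two variables. The curve meets each line $\mu=\mathrm{const}\ne0$ in an arithmetic progression. The growth in $w$ is slow enough for the values on this progression to determine the function on the whole line. To exploit this we must first remove the factor $e^g$.

Let $\mathfrak A$ be the ring of entire functions $P(\mu,w)=\sum_{k\ge0}p_k(w)\mu^k$ whose coefficients $p_k$ are polynomials and which satisfy, for some $C$ and $N$,
$$\log|P(\mu,w)|\le C(1+|\mu|)^N(1+|w|)^{1/2}.$$
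By Cauchy's estimates, $\mathfrak A$ is closed under differentiation, and for $c\ne0$
$$P(ce^{2w},w)=\sum_{k\le n}p_k(w)c^ke^{2kw}+O\big(e^{(2n+3/2)w}\big),\qquad w\to-\infty.\tag{4}$$
In particular, a nonzero element of $\mathfrak A$ does not vanish identically on any curve $\mu=ce^{2w}$.

**Lemma 3.** *There are nonzero $P,Q\in\mathfrak A$ such that $D=P/Q$ on the curve.*

**Proof.** Put $Z=K+wT$ and $Y=\sum_{j<p}(-Z)^j$. Define
$$Q=\det(MY)=\det\big(I-(-Z)^p\big),\qquad P=\det\big(I-(-Z)^p+i\pi TY\big).$$
Thus $P=\det(M(\mu,w+i\pi)Y)$. For $\lambda$ large on the positive imaginary axis, $Q\ne0$. Indeed, for a potential $\|Z\|<1$ there, and for an obstacle the single layer operator is positive. So $D=P/Q$ by (2).

Let $|\mu|\ge1$ and $K_0=K+w_0T$ as in Lemma 1. Each operator under the determinant is $I-(-K_0)^p$ plus finitely many products containing the factor $T$. The singular values of these products are at most $(1+|w|)^p\exp(C|\mu|^{1/2}-cj^{1/d})$. We use the inequalities [18]
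$$|\det(I+X)|\le\det(I+|X|),\qquad \det(I+|X_1+X_2|)\le\det(I+|X_1|)\det(I+|X_2|).$$
They give
$$\log|P|,\ \log|Q|\le C|\mu|^p+C\big(|\mu|^{1/2}+\log(2+|w|)\big)^{d+1}.$$
The maximum principle covers $|\mu|<1$.

The coefficient of $\mu^k$ is unchanged if $T$ is replaced by its Taylor polynomial of degree $k$. After this replacement, $w$ enters only through an operator of bounded rank and norm $O(|w|^p)$. The determinant then grows polynomially in $w$, uniformly for $|\mu|\le1$. So the coefficient is a polynomial. ∎

**Lemma 4.** *Let $P,Q\in\mathfrak A$ be nonzero, and let $P=e^{g(w)}Q$ on the curve with $g$ entire. Then $g(w)=\sum_{k=0}^n\pi_k(w)e^{2kw}$ with polynomials $\pi_k$.*

**Proof.** The restrictions of $P$ and $Q$ to the curve have Nevanlinna characteristic $O(e^{Cr})$. Hence so does $e^g$, and $\max_{|w|=r}\operatorname{Re}g=O(e^{C'r})$. By the Borel–Carathéodory inequality, $g$ is of exponential type.

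Let $\mathcal L=2\mu\partial_\mu+\partial_w$ and $\Psi=\mathcal LP/P-\mathcal LQ/Q$. On the curve, $\Psi=g'$. Write $PQ=\mu^{k_0}(u(w)+O(\mu))$ with a nonzero polynomial $u$. The function $Q\,\mathcal LP-P\,\mathcal LQ$ is also divisible by $\mu^{k_0}$. Therefore $\Psi$ has a Taylor expansion $\sum_{k\ge0}r_k(w)\mu^k$ in which every $u^{k+1}r_k$ is a polynomial. By (4),
$$g'(w)=\sum_{k\le n}r_k(w)e^{2kw}+O\big(e^{(2n+1)w}\big),\qquad w\to-\infty.$$

Let $2n$ exceed the type of $g'$. The function
$$u^{n+1}e^{-2nw}\Big(g'-\sum_{k\le n}r_ke^{2kw}\Big)$$
is entire and of exponential type. It grows at most polynomially on the positive axis and decays exponentially on the negative axis. For a nonzero function of exponential type, the values of the indicator in two opposite directions have nonnegative sum [19]. So this function is zero. This holds for all large $n$. Hence $r_k=0$ for large $k$, and $\Psi=\sum_{k\le n}r_k(w)\mu^k$ identically.

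For every $c\ne0$ the sum $\sum_kc^kr_k(w)e^{2kw}$ is therefore the logarithmic derivative of the meromorphic function $(P/Q)(ce^{2w},w)$. At a zero of $u$ it has at most a simple pole, with integer residue. This residue is a polynomial in $c$, so it is constant. It vanishes at $c=1$.

Thus the sum is entire for every $c\ne0$, and each rational function $r_k$ is a polynomial. It remains to integrate $g'=\sum_kr_ke^{2kw}$. ∎

**5. The spectrum of the scattering matrix.**

**Theorem 1.** *If two scatterers are isoresonant, then for every $\lambda>0$ their scattering matrices have the same eigenvalues other than $1$, with the same multiplicities.*

**Proof.** Apply Lemma 4 to $P_1Q_2$ and $P_2Q_1$, where $P_j,Q_j$ come from Lemma 3. It gives the form of the function $g$ in (3). Fix $\lambda>0$ for which Lemma 2 applies to both scatterers, and let $w=\log\lambda$. Then $\gamma(m)=g(w+i\pi m)$, $m\in\mathbb Z$, is a polynomial in $m$.

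Since $|z_n|=1$, for integer $m$ we have
$$|1+m(z_n-1)|^2=1+m(m-1)|z_n-1|^2\ge1.$$
So $F_\lambda(m)\ne0$, and (1) and (2) give, for either scatterer,
$$D(w+i\pi m)=\frac{F_\lambda(m+1)}{F_\lambda(m)}=\prod_n\Big(1+\frac{z_n-1}{1+m(z_n-1)}\Big).\tag{5}$$
The $n$-th fraction is bounded by $|z_n-1|$ and tends to zero as $m\to+\infty$. By dominated convergence the product tends to $1$. Hence $e^{\gamma(m)}\to1$.

A polynomial with this property satisfies $e^{\gamma(m)}=1$ for all integers $m$. This follows by induction on the degree. The polynomial $\gamma(m+1)-\gamma(m)$ has the same property, so $e^{\gamma(m)}$ does not depend on $m$.

By (5) and $F_\lambda(0)=1$, the functions $F_\lambda$ of the two scatterers agree at $m=0,1,2,\dots$. They are entire and of minimal exponential type, because $\sum|z_n-1|<\infty$. By Carlson's theorem [19] they coincide. Continuity in $\lambda$ extends this to the excluded energies. The zeros of $F_\lambda$ are the points $1/(1-z_n)$, and the theorem follows. ∎

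**6. Recovery of the potential.**

**6.1. Radial potentials.**

**Theorem 2.** *In even dimensions, isoresonant radial potentials $q_1(|x|)$ and $q_2(|x|)$ coincide almost everywhere.*

**Proof.** Let the supports lie in $[0,a]$. On spherical harmonics of degree $\ell$, the operator $S(\lambda)$ is multiplication by $z_\nu(\lambda)=e^{2i\delta_\nu(\lambda)}$, where $\nu=\ell+d/2-1$. This function is real analytic for $\lambda>0$. It is found by matching the regular solution of
$$\varphi''+r^{-1}\varphi'+(\lambda^2-\nu^2r^{-2}-q)\varphi=0$$
with $J_\nu(\lambda r)-\tan\delta_\nu\,Y_\nu(\lambda r)$ at $r=a$.

Let $h(\nu)=a\varphi'(a)/\varphi(a)$ at $\lambda=0$. The substitution $r=ae^{-t}$ turns the equation into the half-line equation
$$-\varphi_{tt}+\tilde q\varphi=-\nu^2\varphi,\qquad \tilde q(t)=a^2e^{-2t}q(ae^{-t}).$$
The regular solution becomes the Jost solution $\varphi\sim e^{-\nu t}$, and $-h(\nu)$ is the Weyl function at $-\nu^2$. So $h$ determines $q$ by Marchenko's theorem [20].

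In a half-plane $\operatorname{Re}\nu\ge\nu_*$ with $\nu_*\ge2$ large, we have $|e^{\nu t}\varphi-1|\le\frac12$ for both potentials. There
$$h(\nu)-\nu=\varphi(0)^{-1}\int_0^\infty\tilde q\,e^{-\nu t}\varphi\,dt$$
is analytic and bounded by $1$. For integers $\nu\ge\nu_*$ the matching gives
$$\tan\delta_\nu(\lambda)=\frac{\pi(\lambda a/2)^{2\nu}}{\Gamma(\nu)\Gamma(\nu+1)}\Big(\frac{\nu-h(\nu)}{\nu+h(\nu)}+o(1)\Big),\qquad\lambda\to0.\tag{6}$$

Call a set of indices *thin* if the reciprocals of its positive elements have a finite sum. By Blaschke's condition, the integer zeros of a nonzero bounded analytic function in the half-plane form a thin set. This Müntz-type argument was used for phase shifts by Ramm [21].

If one potential is zero, Theorem 1 gives $z_\nu\equiv1$ for the other. Then (6) gives $h(\nu)\equiv\nu$, so the other is zero too. Suppose both are nonzero. Then the set $\mathcal E_j$ of indices with $\nu<\nu_*$ or $h_j(\nu)=\nu$ is thin.

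Let $\nu\notin\mathcal E_1$. By (6), $z^{(1)}_\nu-1$ has exact order $\lambda^{2\nu}$ at zero. By Theorem 1 there is an index $\kappa(\nu)$ such that $z^{(1)}_\nu=z^{(2)}_{\kappa(\nu)}$ for uncountably many $\lambda$, and hence for all $\lambda>0$. Comparing orders at zero, we see that:

- the map $\kappa$ is injective;
- $\kappa(\nu)\le\nu$;
- $\kappa(\nu)=\nu$ unless $\kappa(\nu)\in\mathcal E_2$.

The first two properties show that $\kappa^{-1}(\mathcal E_2)$ is thin. So $z^{(1)}_\nu\equiv z^{(2)}_\nu$ outside a thin set, and there $h_1(\nu)=h_2(\nu)$ by (6). Hence $h_1\equiv h_2$ and $q_1=q_2$. ∎

We deduce stability for finite data, in the norm used in [4, 5]. The argument gives no rate.

**Corollary.** *Fix an even $d$ and numbers $a,b,\eta>0$. There are $R$ and $\varepsilon>0$ with the following property. If $\operatorname{supp}q_j\subset[0,a]$, $\|q_j\|_\infty\le b$, and the resonances of $q_1(|x|)$ and $q_2(|x|)$ are $(R,\varepsilon)$-close, then*
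$$\max_{0\le r\le a}\Big|\int_r^a(q_2-q_1)\,dt\Big|<\eta.$$

**Proof.** Otherwise there are counterexamples with $R\to\infty$ and $\varepsilon\to0$. We may assume that both sequences of potentials converge weak-$*$.

Let $V_n\to V$ be one of these sequences. For fixed $w$, factor the cut-off free resolvent as $C_1C_2$ with $C_1,C_2\in\mathfrak S_{2d}$. Then $C_2V_nC_1\to C_2VC_1$ in $\mathfrak S_d$. So the functions $\det_dM(e^{2w},w)$ converge pointwise. They are locally bounded, so they converge locally uniformly.

By Hurwitz's theorem the two limit potentials are isoresonant, and by Theorem 2 they coincide. The primitives of $q_2-q_1$ then tend to zero uniformly, a contradiction. ∎

**6.2. Estimates for non-radial potentials.**

For $\omega\in S^{d-1}$ and $y\perp\omega$, let $XV(\omega,y)=\int_{\mathbb R}V(y+t\omega)\,dt$. We use two published results.

The first is due to Bulger and Pushnitski [22]. Let $V$ be a continuous potential, and let $e^{i\theta_n(\lambda)}$, $-\pi\le\theta_n<\pi$, be the eigenvalues of $S(\lambda)$. Then for $\psi\in C_0^\infty(\mathbb R\setminus\{0\})$
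$$\lim_{\lambda\to\infty}\lambda^{1-d}\sum_n\psi(\lambda\theta_n(\lambda))=(2\pi)^{1-d}\int_{S^{d-1}}\int_{\omega^\perp}\psi\big(-\tfrac12XV\big)\,dy\,d\omega.\tag{7}$$

The second is the heat expansion for $V\in C_0^\infty$ (see [8, 11, 12]):
$$\operatorname{tr}(e^{-tH_V}-e^{-tH_0})\sim t^{-d/2}\sum_{j\ge1}\mathsf h_j(V)t^j,\qquad t\to+0.$$
Here $\mathsf h_{n+2}(V)$ equals $c_n\||\nabla|^nV\|_2^2$, with $c_n\ne0$, plus a universal linear combination of integrals
$$\int\prod_{i=1}^k\partial^{\alpha_i}V\,dx,\qquad3\le k\le n+2,\qquad\sum_i|\alpha_i|=2(n+2-k).\tag{8}$$

**Theorem 3.** *Let $d$ be even and let $V_0\in C_0^\infty(\mathbb R^d)$ be real. If a real $V\in C_0^\infty$ is isoresonant with $V_0$, then $XV$ and $XV_0$ are equimeasurable, and*
$$\|V\|_{H^n}\le C_n(V_0)\quad\text{for all }n.$$
*The set of such $V$ supported in a fixed closed ball is compact in $C^\infty$.*

**Proof.** Equimeasurability follows from Theorem 1 and (7). In particular, $\|XV\|_\infty$ and $\|XV\|_2$ are fixed.

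The spectral shift functions of $V$ and $V_0$ agree on the negative axis, where they count eigenvalues. On the positive axis they are continuous, and $\det S=e^{-2\pi i\xi}$ by the Birman–Krein formula [17]. So they differ there by a constant. By Krein's trace formula the two heat traces differ by a constant, and $\mathsf h_j(V)=\mathsf h_j(V_0)$ for $j\ne d/2$.

Let $V=\sum V_N$, $N=1,2,4,\dots$, be a Littlewood–Paley decomposition with multipliers $\chi_N$. We use the Fourier slice theorem and the identity
$$\int_{S^{d-1}}\int_{\omega^\perp}f(\xi)|\xi|\,d\xi\,d\omega=|S^{d-2}|\int_{\mathbb R^d}f(\xi)\,d\xi.$$
They give $\||\nabla|^{-1/2}V\|_2=c\|XV\|_2$. They also express $V_N$ as an average over $\omega$ of convolutions of $XV(\omega,\cdot)$ with the kernel on $\omega^\perp$ whose symbol is $c|\xi|\chi_N(\xi)$. This kernel has $L_1$ norm $O(N)$. Hence
$$\|V_N\|_\infty\le CN\|XV\|_\infty.\tag{9}$$

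Insert the decomposition into (8). A term vanishes unless its two highest frequencies are comparable. Estimate these two factors in $L_2$ and the others by (9), and sum over the lower frequencies. The integral (8) is then bounded by
$$C\|XV\|_\infty^{k-2}\sum_NN^{2(n+2-k)+k-2}\|V_N\|_2^2\le C(V_0)\|V\|^2_{H^{n-1/2}},$$
because $k\ge3$. For every $\epsilon>0$,
$$\|V\|^2_{H^{n-1/2}}\le\epsilon\||\nabla|^nV\|_2^2+C_\epsilon\||\nabla|^{-1/2}V\|_2^2.$$
For $n\ge d/2$ and small $\epsilon$, the equality $\mathsf h_{n+2}(V)=\mathsf h_{n+2}(V_0)$ therefore bounds $\||\nabla|^nV\|_2$, and hence $\|V\|_{H^n}$.

The Sobolev embedding gives relative compactness. The set is closed by Hurwitz's theorem, as in the Corollary. ∎

**7. Recovery of a plane obstacle.**

We identify $\mathbb R^2$ with $\mathbb C$ and put $(u,v)=\int_\Gamma(G^{-1}u)\,\bar v\,ds$. When two obstacles are compared, the same $L$ is used for both. Let $\Delta_k$ be the Gram determinant of the first $k$ functions in the list $1,x,\bar x,x^2,\bar x^2,\dots$.

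**Lemma 5.** *Isoresonant obstacles have the same numbers $\Delta_k$.*

**Proof.** Let $\lambda>0$ be small and $G_\mu=A(\mu)+w_*B(\mu)$, so that $G_0=G$. By Theorem 1 and (1), the function
$$\frac{\det M(\mu,w)}{\det M(\mu,w_*)}=\det\big(I+(w-w_*)G_\mu^{-1}B(\mu)\big)$$
is the same for both obstacles. Graf's addition theorem gives
$$-2\pi B(\mu;x,y)=J_0(\lambda|x-y|)=\sum_{n\in\mathbb Z}\epsilon_n^2\,e_n(x)\overline{e_n(y)},$$
where $\epsilon_n=(\lambda/2)^{|n|}/|n|!$ and $e_n(x)=\epsilon_n^{-1}J_{|n|}(\lambda|x|)e^{in\arg x}$.

As $\lambda\to0$, $e_n$ tends to $x^n$ for $n\ge0$ and to $\bar x^{|n|}$ for $n<0$. Also $\|e_n\|_{H^1(\Gamma)}\le C^{|n|+1}$. The coefficient of $\big((w_*-w)/2\pi\big)^k$ in the determinant is
$$\sum_{I\subset\mathbb Z,\ |I|=k}\ \prod_{n\in I}\epsilon_n^2\cdot\det\Big[\int_\Gamma(G_\mu^{-1}e_n)\,\bar e_{n'}\,ds\Big]_{n,n'\in I}.$$
The lowest power of $\lambda$ comes from the sets $I$ that minimize $\sum_{n\in I}|n|$. For odd $k$ there is one such set. For even $k$ there are two, exchanged by complex conjugation. In either case the coefficient of that power is a universal positive multiple of $\Delta_k$. ∎

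Let
$$\Phi(\zeta)=c\,(\zeta+a_0+a_1\zeta^{-1}+a_2\zeta^{-2}+\dots),\qquad c>0,$$
map $|\zeta|>1$ conformally onto the exterior of $\Gamma$. The Grunsky coefficients $b_{nj}$ and the Faber polynomials $\phi_n(x)=(x/c)^n+\dots$ satisfy [23]
$$\sum_{n,j\ge1}\frac{b_{nj}}{\zeta^n\eta^j}=-\log\Big(1-\sum_{n,j\ge1}\frac{a_{n+j-1}}{\zeta^n\eta^j}\Big),\qquad\phi_n(\Phi(\zeta))=\zeta^n+n\sum_{j\ge1}b_{nj}\zeta^{-j}.\tag{10}$$
Thus $b_{nj}$ equals $a_{n+j-1}$ plus a real polynomial in $a_1,\dots,a_{n+j-2}$. It is homogeneous of weight $n+j$ if $a_i$ is given weight $i+1$.

**Lemma 6.** *The resonances determine $c$ and positive numbers $\varrho_1,\varrho_2,\dots$ of the form*
$$\varrho_k=\alpha_k-\beta_k|a_k-\gamma_k|^2,\qquad\beta_k>0,\tag{11}$$
*where $\alpha_k,\beta_k,\gamma_k$ are universal continuous functions of $a_1,\dots,a_{k-1}$. In particular, $\varrho_1=1-|a_1|^2$.*

**Proof.** We use the known action of the single layer operator on Faber polynomials (see [24]). Consider the function equal to $\phi_n$ in $\mathcal O$ and to $\bar\zeta^{-n}+n\sum_jb_{nj}\zeta^{-j}$ outside. It is continuous, harmonic off $\Gamma$, and zero at infinity. Computing the jump of its normal derivative at $\zeta=e^{i\theta}$, we get
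$$G^{-1}\phi_n\,ds=2ne^{in\theta}\,d\theta.$$
Likewise $G^{-1}1\,ds=d\theta/\log(L/c)$. So $\Delta_1=2\pi/\log(L/c)$ determines $c$.

The functions $f_n=\phi_n/\sqrt{4\pi n}$ satisfy
$$(f_n,1)=0,\qquad(f_n,f_j)=\delta_{nj},\qquad(f_n,\bar f_j)=\sqrt{nj}\,b_{nj}.\tag{12}$$
Write $u_1,u_2,\dots$ for $f_1,\bar f_1,f_2,\bar f_2,\dots$. Let $\varrho_k$ be the squared distance from $u_{k+1}$ to the span of $u_1,\dots,u_k$. The passage from monomials to Faber polynomials is triangular. So $\varrho_k$ is determined by $c$ and $\Delta_{k+2}/\Delta_{k+1}$.

By (12), the inner products of $u_1,\dots,u_{k+1}$ involve only $a_1,\dots,a_k$. Only $(u_{k+1},u_k)$ involves $a_k$, and it is a nonconstant affine function of $a_k$ or $\bar a_k$. Gram–Schmidt orthogonalization gives (11). ∎

**Theorem 4.**

*(a) Isoresonant obstacles have the same interior Dirichlet eigenvalues, with multiplicities.*

*(b) An obstacle isoresonant with an ellipse is congruent to it. More generally, for $0<a_1<1$ and $n\ge2$ there is $\delta>0$ such that the same holds for the obstacle with*
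$$\Phi(\zeta)=c\big(\zeta+a_1\zeta^{-1}+a_3\zeta^{-3}+\dots+a_{2n-1}\zeta^{1-2n}\big),\qquad a_3,\dots,a_{2n-1}\in(-\delta,\delta).$$

*(c) A continuous family of isoresonant obstacles, all symmetric about a fixed line, consists of translates of one obstacle.*

The analogues of (b) and (c) for the interior problem in [25, 26] concern nearly circular domains. Here the eccentricity in (b) is arbitrary, and (c) needs no convexity.

**Proof.** (a) Write the eigenvalues of $S(\lambda)$ as $e^{-2i\vartheta}$, $0\le\vartheta<\pi$. Eckmann and Pillet [16] proved that $\lambda_0^2$ is an interior Dirichlet eigenvalue of multiplicity $N$ if and only if exactly $N$ phases $\vartheta$ tend to $\pi$ as $\lambda\uparrow\lambda_0$. Now apply Theorem 1.

(b) Let $\tilde a_j$ be the coefficients of an isoresonant obstacle. By Lemma 6 it has the same $c$, and $|\tilde a_1|=a_1$. After a rigid motion, $\tilde a_0=0$ and $\tilde a_1=a_1$. By (a) and Weyl's law the two areas are equal. The area theorem [23] says that the area is $\pi c^2(1-\sum j|a_j|^2)$. Hence
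$$\sum_{j\ge1}j|\tilde a_j|^2=\sum_{j\ge1}j|a_j|^2.\tag{13}$$
For an ellipse, including the disk, $a_j=0$ for $j\ge2$, and (13) finishes the proof.

In the general case it suffices, by (13), to show that $\tilde a_j=a_j$ for $j\le2n-1$. Since $\varrho_2=1-2|a_2|^2/(1-|a_1|^2)$, we have $\tilde a_2=0$. Let $k=2N-1$ with $2\le N\le n$, and suppose that $\tilde a_j=a_j$ for $j<k$.

For both obstacles, $b_{ij}=0$ when $i+j\le2N$ is odd, and $b_{N+1,N}$ equals the coefficient with index $k+1$. So the span of $f_j,\bar f_j$, $j\le N$, splits orthogonally according to the parity of $j$. Projecting $f_{N+1}$ onto the two parts gives
$$\varrho_{k+1}=\alpha_k'-\beta_k'|\tilde a_k-\gamma_k'|^2-\beta''|\tilde a_{k+1}|^2,\qquad\beta_k',\beta''>0.\tag{14}$$
Here $\alpha_k',\beta_k',\gamma_k'$ depend continuously on $a_1,\dots,a_{k-1}$ only. The same formula holds with $a_k$ and $a_{k+1}=0$ in place of $\tilde a_k$ and $\tilde a_{k+1}$. From (11) and (14),
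$$|\tilde a_k-\gamma_k|=|a_k-\gamma_k|,\qquad|\tilde a_k-\gamma_k'|\le|a_k-\gamma_k'|,\tag{15}$$
and equality in the second relation forces $\tilde a_{k+1}=0$.

The numbers $\gamma_k$ and $\gamma_k'$ are real. If $a_3=\dots=a_{k-2}=0$, then (10) gives $b_{NN}=a_k+a_1^N/N$ and $b_{N+1,N-1}=a_k$, while the off-diagonal coefficients of lower weight vanish. In that case $\gamma_k=-a_1^N/N$ and $\gamma_k'=0$. By continuity, for small $\delta$ and all the indices $k$ in question,
$$(a_k-\gamma_k)(\gamma_k'-\gamma_k)>0.$$
This means that $a_k$ is the unique point of the circle in (15) nearest to $\gamma_k'$. Hence $\tilde a_k=a_k$ and $\tilde a_{k+1}=0$, which completes the induction.

(c) Take the line to be the real axis. The coefficients $a_k$ are then real, and they depend continuously on the parameter by Carathéodory's kernel theorem [23]. The number $c$ is constant. If $a_1,\dots,a_{k-1}$ are constant along the family, then (11) leaves at most two real values for $a_k$, so $a_k$ is constant too. Only $a_0$ can vary. ∎
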